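\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A phase transition at $\beta=4$ for the 2d Coulomb gas in a Jordan domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n$ Coulomb particles at inverse temperature $\beta>0$, confined by a hard wall to the interior of an analytic Jordan curve. Almost all of them are pressed against the wall. We prove that some remain at macroscopic distance from it, with probability bounded away from zero, if and only if $\beta<4$. At distance $d\gg1/n$ from the wall the density is of exact order $d^{-2}$ when $\beta<4$, and of exact order $n^{2-\beta/2}d^{-\beta/2}$ when $\beta>4$. At $\beta=4$ the interior density is $(\log n)^{-1+o(1)}$. The proof rests on a Szeg\H{o} type estimate that holds down to the microscopic scale.
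\end{abstract}

\section{Introduction}

Let $\gamma$ be an analytic Jordan curve and $D$ the domain that it encloses. The Coulomb gas in $D$ with a hard wall, at inverse temperature $\beta>0$, is the probability measure
\begin{equation}\label{gas}
d\P_n=\frac1{n!\,Z_n}\prod_{1\le j<k\le n}|z_j-z_k|^\beta\prod_{j=1}^n d^2z_j
\end{equation}
on $D^n$. By scaling we may assume that $\gamma$ has capacity one. The repulsion drives the particles to the wall, and their empirical measure converges to the equilibrium measure $\omega$ of $\gamma$. This leaves open whether any particles stay behind in the interior. Such particles are called \emph{outliers}. They are described by the one-point density $\rho_n$, normalized by $\int_D\rho_n=n$.

For $\beta=2$ the gas is determinantal and $\rho_n(z)$ increases to the Bergman kernel $K_D(z,z)$, so outliers exist. In the unit disc the particles are the eigenvalues of a truncated unitary matrix \cite{ZS}, and the outliers converge to the zeros of a Gaussian power series \cite{PV,Kr}. Butez, Garc\'ia-Zelada, Nishry and Wennman \cite{BGNW} showed that this limit is universal among weakly confined determinantal gases. Johansson and Viklund \cite{JV} obtained the asymptotics of $Z_n$, again for $\beta=2$.

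Much less is known at other temperatures. There are precise theorems for a gas that lives on a curve or an arc \cite{CJ,CJV,JW}, and central limit theorems for two-dimensional droplets \cite{LS,BBNY}, but these do not address outliers. In physics, the boundary layer of \eqref{gas} is the model of counter-ions at a charged line. Mean-field theory predicts that its density decays like the inverse square of the distance. \v{S}amaj and Trizac \cite{ST} inferred from exact computations with finitely many particles that this law breaks down at $\beta=6$. We know of no published result that determines the decay, or decides whether outliers exist, for any $\beta\ne2$.

In this paper we decide the existence of outliers for every $\beta>0$, and find the exact order of the decay for every $\beta\neq4$. Write $d(z)=\operatorname{dist}(z,\gamma)$. Unless otherwise indicated, the constants $c,C$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $D$ and $\beta$, and $n$ is sufficiently large.

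\begin{thm}\label{main}
There is a constant $A$ such that, for all $z\in D$ with $d(z)\ge A/n$,
\begin{equation}\label{profile}
\rho_n(z)\asymp
\begin{cases}
d(z)^{-2},&0<\beta<4,\\
n^{2-\beta/2}\,d(z)^{-\beta/2},&\beta>4.
\end{cases}
\end{equation}
If $\beta=4$ and $S\subset D$ is compact, then for $z\in S$,
\begin{equation}\label{critical}
\frac{c_S}{\log n\,(\log\log n)^3}\le\rho_n(z)\le\frac{C_S\log\log n}{\log n}.
\end{equation}
\end{thm}

In microscopic units, $x=nd(z)$, formula \eqref{profile} reads $\rho_n/n^2\asymp x^{-\max(2,\beta/2)}$. So the mean-field exponent is exact for all $\beta<4$ and wrong for all $\beta>4$.

\begin{cor}\label{outliers}
Let $S\subset D$ be a compact set of positive area. The probability that $S$ contains a particle stays bounded away from zero if $\beta<4$, and tends to zero if $\beta\ge4$.
\end{cor}

The transition has an explicit order parameter. Let $G(a,z)>0$ be the Green function of $D$, with singularity $-\log|z-a|$, and set
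\[
\cG(a)=\sum_{j=1}^nG(a,z_j).
\]
This is the dipole moment of the boundary layer as seen from $a$.

\begin{thm}\label{dipole}
We have $Z_n/Z_{n+1}\asymp n^{2-\beta/2}$ for all $\beta>0$. For fixed $a\in D$, with error terms that may depend on $a$,
\[
\E_n[\cG(a)]=
\begin{cases}
\big(\frac2\beta-\frac12\big)\log n+O(1),&\beta<4,\\
\big(\frac14+o(1)\big)\log\log n,&\beta=4,\\
O(1),&\beta>4.
\end{cases}
\]
\end{thm}

The coefficient of $\log n$ suggests that $\rho_n(z)\to(4/\beta-1)K_D(z,z)$ for $\beta<4$. We do not prove that this limit exists, and we do not remove the factors $\log\log n$ from \eqref{critical}.

To state the estimate behind these results, let
\[
h(a,z)=G(a,z)+\log|z-a|,\qquad H(a)=\sum_{j=1}^nh(a,z_j).
\]
The function $h$ is symmetric and harmonic in each variable, and $h(a,a)=\log d(a)+O(1)$ by Koebe's theorem.

\begin{thm}\label{szego}
Let $\beta>0$. There is a constant $A_1$ such that, uniformly for $t_1,t_2\in[0,1]$ and $a_1,a_2\in D$ with $d(a_i)\ge A_1/n$,
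\[
\log\E_n\Big[\exp\Big(\beta\sum_{i=1}^2t_iH(a_i)\Big)\Big]=-\frac\beta2\sum_{i,k=1}^2t_it_kh(a_i,a_k)+O(1).
\]
Moreover, $\E_n[H(a_1)]=O(1)$.
\end{thm}

The method comes from Courteaut and Johansson \cite{CJ}, and goes back to \cite{J88}. They displace the particles along the curve by the solution of a Cauchy integral equation, chosen so that the first order change of the energy is the linear statistic under study. They then compute a free energy by integrating along a dilation in a conformal coordinate. We do the same, with two differences: our particles can leave the curve, and our test functions are singular at distance $O(1/n)$ from it. Two further ideas are borrowed. Testing a loop equation against its own quadratic part is due to Bourgade, Mody and Pain \cite{BMP}, and Lemma \ref{counts} is a version of Thoma's isotropic averaging \cite{Th}. The existence of outliers for $\beta<4$ is then obtained from a residue identity for the Blaschke product of the particles.

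Section \ref{sec:prel} contains deterministic preliminaries and the solution of the integral equation. Theorem \ref{szego} is proved in Section \ref{sec:szego}, and the other results in Section \ref{sec:density}.

\section{Preliminaries and an integral equation}\label{sec:prel}

\subsection{Preliminaries}
Let $\Omega$ be the exterior of $\gamma$. Let $f:D\to\D$ and $\psi:\Omega\to\{|w|>1\}$ be conformal, with $\psi(z)\sim z$ at infinity, and put $o=f^{-1}(0)$ and $\nu=\psi/\psi'$. On $\gamma$ we have $d\omega=dz/(2\pi\i\nu)$. The logarithmic potential of $\omega$ vanishes on $\overline D$ and equals $\log|\psi|$ on $\Omega$. Hence
\begin{equation}\label{omega}
\int h(a,z)\,d\omega(z)=0,\qquad
\int\frac{d\omega(z)}{p-z}=\begin{cases}0,&p\in D,\\1/\nu(p),&p\in\Omega.\end{cases}
\end{equation}

Write $\Delta(a,r)$ for an open disc, $\cN_r=\{z\in\C:d(z)<r\}$ and $D_r=D\cup\cN_r$. Both $f$ and $\psi$ continue across $\gamma$, and the Schwarz reflection $z^*$ satisfies $f(z^*)=1/\overline{f(z)}$ and $\psi(z^*)=1/\overline{\psi(z)}$. Fix $\delta>0$ so small that $\cN_{200\delta}$ is a tubular neighborhood of $\gamma$, not containing $o$, to which $f$ and $\psi$ extend conformally, and on which the derivative of the reflection has modulus in $[\frac{10}{11},\frac{11}{10}]$. Let $\gamma'=\{z\in\Omega:d(z)=\delta/4\}$. Let $\chi$ be a smooth cutoff equal to $1$ on $\cN_{20\delta}$ and supported in $\cN_{50\delta}$.

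We call a function on $D_{9\delta}$ \emph{regular} if it is holomorphic in $\cN_{9\delta}$ and its $C^4$ norm is at most $C$.

\begin{lemma}\label{hprops}
Let $a\in D$.
\begin{enumerate}
\item[(a)] If $d(a)>20\delta$, then $\partial_zh(a,z)$ is regular. Otherwise $\partial_zh(a,z)-\frac1{2(z-a^*)}$ is regular.
\item[(b)] Let $0<y\le\min(d(a),\delta/2)$. The function $h(o,\cdot)$, and each unit directional derivative of $h(a,\cdot)$ with respect to $a$, has the form $\Re\int(W-z)^{-1}d\mu(W)$ on $\overline D$. Here $\mu$ is a complex measure on $\{W\in\Omega:y/2\le d(W)\le\delta\}$ of total variation at most $C$.
\item[(c)] If $0\le r\le1$ and $f(a')=rf(a)$, then $h(a,z)\le h(a',z)+C(1-r)$ for all $z\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
h(a,z)=\log\big|1-\overline{f(a)}f(z)\big|+\Re\log\frac{z-a}{f(z)-f(a)},
\]
and the last logarithm is holomorphic and bounded on $D_{100\delta}^2$. The function $1-\overline{f(a)}f(z)$ can vanish only at $z=a^*$, and this zero is simple. Subtracting the resulting pole and using the maximum principle gives (a).

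In the same way, the derivative in (b) is the real part of a bounded holomorphic function on $D_{\delta/3}$, plus a term $\Re\frac{c_0}{a^*-z}$ with $|c_0|\le C$ when $d(a)\le\delta/2$. Cauchy's formula on $\gamma'$ gives (b), and it also applies to $h(o,\cdot)$. Part (c) follows from the inequality $|1-x|\le\frac2{1+r}|1-rx|$ for $|x|\le1$.
\end{proof}

For a configuration $z_1,\dots,z_n$ set $\xi=\sum_j\delta_{z_j}-n\omega$, and write $\xi(g)=\int g\,d\xi$. For $p\in\Omega$ let
\[
\Xi(p)=\xi\Big(\frac1{p-\cdot}\Big),\qquad
\Pi(p)=\sum_j\frac1{|p-z_j|^2},\qquad
\Gamma(p)=\sum_j\frac{d(z_j)}{|p-z_j|^2}.
\]
The macroscopic fluctuations will be measured by
\[
\cS=\int_{\gamma'}|\Xi(p)|\,|dp|,\qquad \cR=1+\cS+\sum_jd(z_j).
\]
Note that $\cR\le Cn$. For a function $v$ put $K_v(z,z')=(v(z)-v(z'))/(z-z')$ and $K_v(z,z)=\partial v(z)$.

\begin{lemma}\label{smooth}
If $b$ is regular, then $|\xi(b)|\le C\cR$ and $|\iint K_b\,d\xi\,d\xi|\le C\cR^2$.
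\end{lemma}

\begin{proof}
Let $\cA$ be the space of $g\in C^1(\overline D)$ whose restriction to $\gamma$ has a bounded holomorphic extension $\tilde g$ to $\cN_\delta$, with norm $\|g\|_{\cA}=\|g\|_{C^1}+\sup|\tilde g|$. Let $u$ be the harmonic extension of $g|_\gamma$ to $D$. Reflection of $u-\tilde g$ continues $u$ to $D_{\delta/2}$, with $|u|\le C\|g\|_{\cA}$. So $u=g_1+\bar g_2$, with $g_1,g_2$ holomorphic and bounded by $C\|g\|_{\cA}$ on $D_{\delta/3}$. Cauchy's formula on $\gamma'$ gives $|\xi(u)|\le C\cS\|g\|_{\cA}$. Since $|g-u|\le C\|g\|_{\cA}d(z)$, we get
\begin{equation}\label{Abound}
|\xi(g)|\le C\cR\|g\|_{\cA}.
\end{equation}

This proves the first claim. For the second, let $\chi_0$ be a smooth function equal to $0$ on $\cN_{2\delta}$ and to $1$ outside $\cN_{3\delta}$. The bounded kernel $\chi_0(z)\chi_0(z')K_b(z,z')$ contributes at most $C(\sum_jd(z_j))^2$. The remaining kernel has bounded $C^2$ norm, and it is holomorphic in each variable when that variable lies in $\cN_{2\delta}$. Apply \eqref{Abound} to it in one variable and then in the other.
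\end{proof}

In the rest of this section we fix $W\in\Omega$ with $d(W)\le\delta$, and write
\[
w=\psi(W),\qquad s=\nu(W)\Xi(W),\qquad \Gamma=\Gamma(W),\qquad \Delta_k=\Delta\big(W^*,\tfrac k{10}d(W^*)\big).
\]
Let $N$ be the number of particles in $\Delta_3$, so that $N\le Cd(W)\Gamma$. Let $\xi'$ be $\xi$ with these particles removed, and put $\Xi'(p)=\xi'(1/(p-\cdot))$.

\begin{lemma}\label{kernels}
We have
\begin{gather}
c\,d(W)\Pi(W)\le\tfrac n2+\Re s+C\cR,\label{poisson}\\
\big|\overline{\nu(p)\Xi'(p)}+\nu(p^*)\Xi(p^*)\big|\le C(\Gamma+\cR),\qquad p\in\Delta_2.\label{reflect}
\end{gather}
\end{lemma}

\begin{proof}
Write $\zeta=\psi(z)$. For $p\in\cN_{2\delta}$, the difference
\[
\frac{\nu(p)}{p-z}-\chi(z)\frac{\psi(p)}{\psi(p)-\zeta}
\]
is regular, because the poles cancel. Take $p=W$ and use Lemma \ref{smooth}, the bound $\sum_j(1-\chi(z_j))\le C\cR$, and
\[
\Re\frac w{w-\zeta}=\frac12+\frac{|w|^2-|\zeta|^2}{2|w-\zeta|^2},\qquad\int\frac{w}{w-\zeta}\,d\omega=1.
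\]
This gives \eqref{poisson}.

For \eqref{reflect}, let $w'=\psi(p^*)$, so that $\psi(p)=1/\bar w'$. Then
\[
\overline{\Big(\frac{\psi(p)}{\psi(p)-\zeta}\Big)}+\frac{w'}{w'-\zeta}=1+\frac{w'(1-|\zeta|^2)}{(1-w'\bar\zeta)(w'-\zeta)}.
\]
The last term vanishes on $\gamma$ and is $O(d(z)/|W-z|^2)$ outside $\Delta_3$. Integrate against $\chi\,d\xi'$ and use Lemma \ref{smooth}. Restoring the removed particles in $\Xi(p^*)$ and in the regular terms costs $O(N/d(W))=O(\Gamma)$.
\end{proof}

Since $\cR\le Cn$, the bound \eqref{poisson} gives
\begin{equation}\label{Pi}
\Pi(p)\le C\,\frac{n+|\Xi(p)|}{\min(d(p),\delta)},\qquad p\in\Omega,
\end{equation}
the case $d(p)>\delta$ being trivial. It also gives $|n+s|\ge n/2-C\cR$, and therefore
\begin{equation}\label{coercive}
n+|s|\le C|n+s|+C\cR.
\end{equation}

\subsection{The integral equation}
We need a vector field tangent to $\gamma$ that changes the energy, to first order, by a multiple of $ns$. As in \cite{CJ}, this is an equation for a Cauchy integral over $\gamma$. For our test function it can be solved explicitly.

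Let $\eta$ be a smooth cutoff supported in $\Delta_1$ and equal to $1$ on $\Delta_{1/2}$, with $|\nabla\eta|\le C/d(W)$. Set $q(z)=(1-\eta(z))/(W^*-z)$ and
\[
v_1=\frac{\chi\nu\psi}{w-\psi},\qquad
v_2=\frac{\chi\nu}{\bar w\psi-1}+\frac{\nu(W^*)^2\eta}{W^*-z},\qquad
X=v_1\partial_z-\bar v_2\partial_{\bar z}.
\]
Computing the residues at $W$ and $W^*$, we find
\begin{equation}\label{vparts}
v_1=\frac{\nu(W)^2}{W-z}+b_1,\qquad v_2=-\nu(W^*)^2q+b_2,
\end{equation}
with $b_1,b_2$ regular. In particular $|v_k|\le C|W-z|^{-1}$ and $|\nabla v_k|\le C|W-z|^{-2}$ on $\overline D$.

\begin{lemma}\label{inteq}
The complex vector field $X$ is tangent to $\gamma$. In the coordinate $\zeta=\psi(z)=e^{\i\theta}$ it equals $\frac{\zeta}{w-\zeta}\frac1\i\partial_\theta$ there. For $z\in\overline D$,
\[
\int K_{v_1}(z,z')\,d\omega(z')=\frac{\nu(W)}{W-z}-1,\qquad\int K_{v_2}(z,z')\,d\omega(z')=0.
\]
\end{lemma}

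\begin{proof}
Near $\gamma$ we have $\nu\partial_z=\zeta\partial_\zeta$, and on $\gamma$ the conjugate of $1/(\bar w\zeta-1)$ is $\zeta/(w-\zeta)$. This gives the first claim. For $z\in D$, \eqref{omega} shows that
\[
\int K_{v}(z,z')\,d\omega(z')=\frac1{2\pi\i}\int_\gamma\frac{v(z')}{\nu(z')}\frac{dz'}{z'-z}.
\]
Move the contour to infinity. The function $\psi/(w-\psi)$ tends to $-1$ there and has residue $-\nu(W)$ at $W$. The function $1/(\bar w\psi-1)$ is holomorphic in $\Omega$ and vanishes at infinity. The case $z\in\gamma$ follows by continuity.
\end{proof}

\section{A Szeg\H{o} type estimate}\label{sec:szego}

Let $1/n\le y\le\delta/2$. A \emph{potential of scale $y$} is a function
\[
U=\beta t_1h(a_1,\cdot)+\beta t_2h(a_2,\cdot),\qquad t_i\in[0,1],\quad d(a_i)\ge y.
\]
Let $\E_U$ be expectation with respect to the probability measure with density proportional to
\[
F=\prod_{j<k}|z_j-z_k|^\beta\prod_je^{U(z_j)},
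\]
and let $\|\cdot\|_k$ be the $L^k$ norm for this measure. We call the points $a_i^*$ with $d(a_i)\le20\delta$ the \emph{poles} of $U$. All estimates below are uniform in $U$ and $y$. Put $L=\log(2+ny)$.

\subsection{A priori bounds}

\begin{lemma}\label{counts}
For $a\in D$, the number of particles in $\Delta(a,d(a)/2)$ has $L^k$ norm at most $C_k$, for every $k\geq1$. The one-point density under $\E_U$ is at most $Cd(z)^{-2}$.
\end{lemma}

\begin{proof}
Let $N_0$ and $N_1$ count the particles in $\Delta(a,d(a)/40)$ and in $\Delta(a,d(a)/2)$, and let $R=d(a)/4$. Suppose that $z_1,\dots,z_k$ lie in the smaller disc. Replace them by independent points $z_i'$, uniform in $\Delta(z_i,R)$, and keep the other particles fixed.

The function $\log F-\beta\sum_{i<j\le k}\log|z_i-z_j|$ is a sum of subharmonic functions of $z_1,\dots,z_k$, so averaging can only increase it. The mean of $\log|z_i'-z_j'|$ is at least $\log R-\frac12\ge\log|z_i-z_j|+\log2$. By Jensen's inequality, $F(z)$ is at most $2^{-\beta k(k-1)/2}$ times the mean of $F(z')$. Integrating, we get
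\[
\E_U[(N_0)_k]\le2^{-\beta k(k-1)/2}\,\E_U[(N_1)_k],\qquad (x)_k=x(x-1)\cdots(x-k+1).
\]

Let $m_k=\sup_a\E_U[N_0^k]\le n^k$. The larger disc is covered by a bounded number $M$ of discs $\Delta(a',d(a')/40)$, and $N_0^k\le2^k(N_0)_k+(2k)^k$. Hence
\[
m_k\le(2M)^k2^{-\beta k(k-1)/2}m_k+(2k)^k.
\]
For large $k$ the coefficient on the right is below $1/2$, which proves the first claim. The second follows since the one-point density is subharmonic in $D$.
\end{proof}

Cover $D$ by Whitney discs. If $g>0$ varies by a bounded factor on each of them, then Lemma \ref{counts} and the triangle inequality give
\[
\Big\|\sum_{j:\,d(z_j)>1/n}g(z_j)\Big\|_4\le C\int_{D\cap\{d>1/2n\}}g\,d(z)^{-2}\,d^2z.
\]
The integral of $|W-z|^{-2}$ over the inner parallel curve $\{d=t\}$ is $O(1/(t+d(W)))$. So, for $y/8\le d(W)\le\delta$,
\begin{equation}\label{Gamma}
\Big\|\sum_jd(z_j)\Big\|_4\le C\log n,\qquad
\Gamma(W)\le\frac{\Pi(W)}n+\Gamma',\quad\text{with }\ \|\Gamma'\|_4\le\frac{CL}y.
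\end{equation}

\begin{lemma}\label{crude}
We have $\|\cR\|_4\le C\sqrt{n\log n}$.
\end{lemma}

\begin{proof}
This is a standard energy estimate. Let $\mu$ be obtained by spreading each particle uniformly over a circle of radius $1/n$, and let $I\ge0$ be the logarithmic energy of $\mu-n\omega$. The potential of $\omega$ is $O(1/n)$ on the support of $\mu$. By subharmonicity,
\[
\sum_{j\ne k}\log|z_j-z_k|\le n\log n+\iint\log|z-z'|\,d\mu\,d\mu\le n\log n+Cn-I.
\]
For $p\in\gamma'$, the number $\Xi(p)$ is the integral against $\mu-n\omega$ of a smooth cutoff of $1/(p-z)$ with bounded Dirichlet integral. Hence $\cS^2\le CI$. Since $|U|\le C\log n$, we obtain $F\le\exp(Cn\log n-c\cS^2)$.

Next let $\mu_0$ be the law of $\psi^{-1}(re^{\i\theta})$, with $\theta$ uniform and $r$ uniform in $[1-1/n,1]$. Its density is at most $Cn$. The Grunsky expansion of $\log\frac{\psi^{-1}(\zeta)-\psi^{-1}(\zeta')}{\zeta-\zeta'}$ contains only negative powers, so $\iint\log|z-z'|\,d\mu_0\,d\mu_0$ is the mean of $\log\max(r,r')$, which is at least $-2/n$. Jensen's inequality with respect to $\mu_0^{\otimes n}$ gives $\int F\ge e^{-Cn\log n}$.

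The probability that $\cS>t$ is thus at most $\exp(Cn\log n-ct^2)$. Together with \eqref{Gamma} this proves the lemma.
\end{proof}

\subsection{The change of variables}
Let $y/8\le d(W)\le\delta$. We move all particles along $X$, and use the infinitesimal form of this change of variables. Since $X$ is tangent to $\gamma$ and $X\log F$ is bounded, integration by parts gives
\begin{equation}\label{loop}
\E_U[\cY\Psi]=-\E_U[X\Psi],\qquad \cY=\sum_j\dv X(z_j)+X\log F,
\end{equation}
for $\Psi\in C^1(\overline D^n)$. Here $\dv X=\partial v_1-\overline{\partial v_2}$. Writing $g_0=(1-\frac\beta4)\dv X+XU$, we have
\[
\cY=\frac\beta4\sum_{j,k}\big(K_{v_1}-\overline{K_{v_2}}\big)(z_j,z_k)+\sum_jg_0(z_j).
\]

Define the symmetric kernel $J=K_q-q\otimes q$. It vanishes unless one of the variables lies in $\Delta_1$, and a computation gives
\begin{equation}\label{J}
J(z,z')=-\frac{\eta(z)}{(W^*-z')(z-z')},\qquad z'\notin\Delta_1.
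\end{equation}
By \eqref{omega}, $J$ integrates to zero against $\omega$ in either variable. Also $|J(z,z')|\le C|W-z'|^{-2}$ for $z\in\Delta_3$ and $z'\in\overline D$.

\begin{lemma}\label{decomp}
We have
\begin{equation}\label{Y}
\cY=\frac\beta2s(n+s)+\cY_1+O\big((\Gamma+\cR)(|s|+\Gamma+\cR)\big),
\end{equation}
where $\cY_1=\sum_jg_0(z_j)+\frac\beta4\overline{\nu(W^*)^2\sum_{j,k}J(z_j,z_k)}$. Moreover,
\begin{equation}\label{Y1crude}
|\cY_1|\le C(1+N)\Pi(W)+C\sum_{p\text{ pole of }U}\Pi(p).
\end{equation}
If $d(W)\ge y/2$, then also
\begin{equation}\label{Y1fine}
\Big|\cY_1-n\int g_0\,d\omega\Big|\le C(1+N)^2\,\frac\Theta y,
\end{equation}
where $\Theta=y^{-1}+\Gamma+\cR+\sum_p\sup_{\Delta(p,d(p)/2)}|\Xi|$, and the sum is over $W$ and the poles of $U$.
\end{lemma}

\begin{proof}
Insert $\sum_j\delta_{z_j}=n\omega+\xi$. By Lemma \ref{inteq}, \eqref{omega}, \eqref{vparts} and Lemma \ref{smooth},
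\begin{align*}
\sum_{j,k}K_{v_1}(z_j,z_k)&=2ns+s^2+O(\cR^2),\\
\sum_{j,k}K_{v_2}(z_j,z_k)&=-\nu(W^*)^2\Big(\xi(q)^2+\sum_{j,k}J(z_j,z_k)\Big)+O(\cR^2).
\end{align*}
Now $\xi(q)=\Xi'(W^*)+O(\Gamma)$, so \eqref{reflect} gives $\overline{\nu(W^*)\xi(q)}=-s+O(\Gamma+\cR)$. This proves \eqref{Y}. The estimate \eqref{Y1crude} follows from the pointwise bounds on $v_k$, $\nabla v_k$ and $J$, and from Lemma \ref{hprops}(a).

For \eqref{Y1fine} we must bound $\xi(g_0)$ and $\sum J(z_j,z_k)$. The particles in $\Delta_3$ contribute $O(N/y^2)$ to the first quantity, and pairs of them contribute $O(N^2/y^2)$ to the second. By \eqref{vparts}, \eqref{J} and Lemma \ref{hprops}(a), what remains is a sum of $O(1+N)$ terms, with bounded coefficients, each of which is of one of the forms
\[
\xi'(b),\qquad\xi'\Big(\frac b{p-\cdot}\Big),\qquad\xi'\Big(\frac1{(p-\cdot)(p'-\cdot)}\Big),
\]
or a conjugate of these. Here $b$ is regular, and each of $p,p'$ is $W$, a pole of $U$, or a point of $\Delta_1$.

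The function $\Xi'$ is holomorphic on $\Delta_2$ and on the discs in the definition of $\Theta$. It is $O((1+N)\Theta)$ there: on the latter discs because $|\Xi'-\Xi|\le CN/y$, and on $\Delta_2$ by \eqref{reflect}, since $\Delta_2^*\subset\Delta(W,d(W)/2)$.

Terms of the first form are $O(\cR+N)$. In the second form, write
\[
\frac{b(z)}{p-z}=\frac{b(p)}{p-z}+\frac{b(z)-b(p)}{p-z}
\]
if $d(p)\le5\delta$. The last quotient has bounded norm in $\cA$, and so does the whole function if $d(p)>5\delta$. By \eqref{Abound} these terms are $O((1+N)\Theta)$. The third form equals $(\Xi'(p)-\Xi'(p'))/(p'-p)$. This is $O((1+N)\Theta/y)$, directly if $|p-p'|\ge cy$, and by Cauchy's estimate otherwise.
\end{proof}

\begin{prop}\label{L2}
There is a constant $A_0$ such that, if $y\ge A_0/n$, then
\[
\|\Xi(p)\|_2+\|\cR\|_2+\|\Gamma(W)\|_2\le C\big(L/y+\log n\big)
\]
for all $p,W\in\Omega$ with $d(p)\ge y/8$ and $y/8\le d(W)\le\delta$.
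\end{prop}

\begin{proof}
The constants in this proof do not depend on $A_0\ge1$ until it is chosen. Set
\[
V=(n/y+n\log n)^{1/2},\qquad\sigma=\sup\{\|\Xi(p)\|_4:p\in\Omega,\ d(p)\ge y/8\}<\infty.
\]
Note that $L/y\le CV$. By \eqref{Pi}, \eqref{Gamma} and Lemma \ref{crude},
\[
\|\Pi(p)\|_4\le C(n+\sigma)/y\le C(V^2+\sigma V),\qquad\|\Gamma\|_4+\|\cR\|_4\le C(\sigma/A_0+V).
\]
Let $Q=s(n+s)$. Then \eqref{Y}, \eqref{Y1crude} and Lemma \ref{counts} give
\[
\|\cY-\tfrac\beta2Q\|_2\le C(\sigma^2/A_0+\sigma V+V^2).
\]

Use \eqref{loop} with $\Psi=\overline Q$. We have $|X\bar s|\le C\sum_j|W-z_j|^{-3}\le C\Pi(W)/y$, so $|X\overline Q|\le C(n+|s|)^2/y^2$ by \eqref{Pi}. It follows that
\[
\tfrac\beta2\|Q\|_2^2\le C(n+\sigma)^2/y^2+\|Q\|_2\,\|\cY-\tfrac\beta2Q\|_2,
\]
and hence $\|Q\|_2\le C(\sigma^2/A_0+\sigma V+V^2)$. By \eqref{coercive}, $|s|(n+|s|)\le C|Q|+C|s|\cR$. Therefore
\begin{equation}\label{boot}
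n\|s\|_2+\|s\|_4^2\le C(\sigma^2/A_0+\sigma V+V^2).
\end{equation}

For $d(p)>\delta$, Cauchy's formula gives $|\Xi(p)|\le C\cR$, so $\|\Xi(p)\|_4\le CV$. Taking the supremum over $W$ in \eqref{boot} we get $\sigma^2\le C(\sigma^2/A_0+\sigma V+V^2)$. Choose $A_0$ large. Then $\sigma\le CV$, and \eqref{boot} yields $\|s\|_2\le C(1/y+\log n)$.

This applies on $\gamma'$, so the same bound holds for $\|\cR\|_2$, and hence for $\|\Xi(p)\|_2$ when $d(p)>\delta$. The bound for $\Gamma$ follows from \eqref{Pi} and \eqref{Gamma}.
\end{proof}

\subsection{Computing the expectation}
Put $\varepsilon_n(y)=n^{-1}(L/y+\log n)^2$.

\begin{prop}\label{mean}
Let $y\ge A_0/n$ and $y/2\le d(W)\le\delta$. Then
\begin{equation}\label{meanformula}
\E_U[\Xi(W)]=-\sum_it_i\Big(\frac1{W-a_i}-\int\frac{d\omega(z)}{W-z}\Big)+O(1+\varepsilon_n(y)).
\end{equation}
For real $\Psi\in C^1(\overline D^n)$ with $|\Psi|\le1$,
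\begin{equation}\label{cov}
|\Cov_U(\Xi(W),\Psi)|\le C\varepsilon_n(y)+Cn^{-1}\E_U|X\Psi|.
\end{equation}
\end{prop}

\begin{proof}
The supremum of $|\Xi|$ on $\Delta(p,d(p)/2)$ is at most $C$ times its mean on $\Delta(p,3d(p)/4)$. So Proposition \ref{L2} gives $\|\Theta\|_2^2\le Cn\varepsilon_n(y)$. By \eqref{Y}, \eqref{Y1fine} and Lemma \ref{counts},
\begin{equation}\label{linear}
\E_U\Big|\frac{\cY}n-\frac\beta2s-\int g_0\,d\omega\Big|\le C\varepsilon_n(y).
\end{equation}
From \eqref{loop} we have $\E_U[\cY]=0$ and $\Cov_U(\cY,\Psi)=-\E_U[X\Psi]$. This proves \eqref{cov}.

It remains to compute $\int g_0\,d\omega$. Differentiating \eqref{omega} and using \eqref{vparts}, we see that $\int\dv X\,d\omega=O(1)$. Let $U_+$ be the bounded harmonic extension of $U|_\gamma$ to $\Omega$, and let $\hat U_k$ be the Fourier coefficients of $U\circ\psi^{-1}$ on the unit circle. Lemma \ref{inteq} gives
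\[
\int XU\,d\omega=-\sum_{k\ge1}k\hat U_{-k}w^{-k}=\nu(W)\,\partial U_+(W).
\]
Since $h(a,z)=\log|z-a|$ on $\gamma$, we have $U_+(z)=\beta\sum_it_i(\log|z-a_i|-\log|\psi(z)|)$. Inserting this in \eqref{linear} proves \eqref{meanformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{szego}]
Let $a_i(\tau)=f^{-1}(\tau f(a_i))$ for $0\le\tau\le1$, and $U_\tau=\beta\sum_it_ih(a_i(\tau),\cdot)$. We have $d(a_i(\tau))\asymp1-\tau|f(a_i)|$. So, if $A_1$ is large, $U_\tau$ has scale $y_\tau=\max(A_0/n,c(1-\tau))$ for a small constant $c$.

By \eqref{omega}, $\int\dot U_\tau\,d\omega=0$. Lemma \ref{hprops}(b), \eqref{meanformula} and the symmetry of $h$ give
\begin{align*}
\frac d{d\tau}\log\E_n\big[e^{\xi(U_\tau)}\big]=\E_{U_\tau}[\xi(\dot U_\tau)]
&=-\sum_it_i\dot U_\tau(a_i(\tau))+O(1+\varepsilon_n(y_\tau))\\
&=-\frac\beta2\frac d{d\tau}\sum_{i,k}t_it_kh(a_i(\tau),a_k(\tau))+O(1+\varepsilon_n(y_\tau)).
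\end{align*}
The error is integrable, uniformly in $n$, since
\[
\int_0^1\varepsilon_n(y_\tau)\,d\tau\le C+C\int_1^\infty\frac{\log^2(2+x)}{x^2}\,dx.
\]
At $\tau=0$ both points equal $o$. Along the segment $tU_0$, $0\le t\le1$, the scale is $\delta/2$, and the same two results give $\E_{tU_0}[\xi(U_0)]=O(1)$. Thus $\log\E_n[e^{\xi(U_0)}]=O(1)$, and the first statement follows.

For the second, apply \eqref{meanformula} with $U=0$, at the scales $y_\tau$, to $H(o)$ and to $\frac d{d\tau}H(a_1(\tau))$.
\end{proof}

\section{The partition function and the density}\label{sec:density}

Set
\[
\lambda_n=Z_n/Z_{n+1},\qquad\kappa=2-\beta/2,\qquad d_n(z)=\max(d(z),1/n).
\]
Fix a large constant $A_2\ge2A_1$, and let $a\in D$ satisfy $d(a)\ge A_2/n$. Write $\E_n^a$ for $\E_U$ with $U=\beta h(a,\cdot)$, and $\E_n^\bullet$ for either of $\E_n$ and $\E_n^a$. Since $\prod_j|a-z_j|=e^{H(a)-\cG(a)}$, Theorem \ref{szego} gives
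\begin{equation}\label{rho}
\rho_{n+1}(a)=\lambda_n\E_n\big[e^{\beta H(a)-\beta\cG(a)}\big]\asymp\lambda_n\,d(a)^{-\beta/2}\,\E_n^a\big[e^{-\beta\cG(a)}\big].
\end{equation}
So we have to estimate $\lambda_n$ and $\cG(a)$.

Let $f_a$ be a conformal map of $D$ onto $\D$ with $f_a(a)=0$, so that $G(a,\cdot)=-\log|f_a|$. We have
\begin{equation}\label{fa}
|1-\overline{f(a)}f(z)|\asymp d(a)+|z-a|,\qquad1-|f_a(z)|^2\asymp\frac{d(a)d(z)}{(d(a)+|z-a|)^2}.
\end{equation}
The density bound in Lemma \ref{counts} gives
\begin{equation}\label{near}
\E_n^\bullet\sum_{z_j\in\Delta(a,d(a)/2)}G(a,z_j)\le C.
\end{equation}

\subsection{Adding a particle}
Let $\cG_j=\sum_{k\ne j}G(z_j,z_k)\ge0$.

\begin{lemma}\label{insert}
We have $\lambda_n\asymp n^\kappa$. For every measurable $g\ge0$,
\begin{equation}\label{gnz}
\E_n^\bullet\Big[\sum_jg(z_j)e^{\beta\cG_j}\Big]\le Cn^\kappa\int_Dg\,d_n^{-\beta/2}\,d^2z.
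\end{equation}
\end{lemma}

\begin{proof}
Let $t=0$ for $\E_n$ and $t=1$ for $\E_n^a$. The left side of \eqref{gnz} equals
\[
\lambda_{n-1}\int_Dg(z)\,e^{\beta th(a,z)}\,\frac{\E_{n-1}[e^{\beta tH(a)+\beta H(z)}]}{\E_n[e^{\beta tH(a)}]}\,d^2z.
\]
By Lemma \ref{hprops}(c), for each $z$ there is a point $z'$ with $d(z')\ge2A_1/n$, $d(z')\asymp d_n(z)$ and $h(z,\cdot)\le h(z',\cdot)+C/n$. Then $H(z)\le H(z')+C$. By Theorem \ref{szego}, the factor multiplying $g(z)$ is at most
\[
C\exp\big(\beta th(a,z)-\beta th(a,z')-\tfrac\beta2h(z',z')\big)\le Cd_n(z)^{-\beta/2}.
\]
This proves \eqref{gnz} with $\lambda_{n-1}$ in place of $n^\kappa$. In particular $\rho_n\le C\lambda_{n-1}n^{\beta/2}$.

Since $\rho_n\le Cd^{-2}$, there is a constant $C_1$ such that the layer $\{d\le C_1/n\}$ carries at least half of the mass of $\rho_n$. Hence $n/2\le C\lambda_{n-1}n^{\beta/2-1}$, that is, $\lambda_{n-1}\ge cn^\kappa$.

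For the opposite bound take $d(a)=A_2/n$. By \eqref{fa}, the particles outside $\Delta(a,d(a)/2)$ contribute at most $Cd(a)\Gamma(a^*)$ to $\cG(a)$. Proposition \ref{L2} with $y=d(a)$, together with \eqref{near}, gives $\E_n^a[\cG(a)]\le C$. Now \eqref{rho} and Jensen's inequality yield $c\lambda_nn^{\beta/2}\le\rho_{n+1}(a)\le Cn^2$.
\end{proof}

Combining \eqref{gnz} with Lemma \ref{counts}, we see that the one-point density under $\E_n^\bullet$ satisfies
\begin{equation}\label{upper}
\rho_n^\bullet(z)\le C\min\big(d_n(z)^{-2},\ n^\kappa d_n(z)^{-\beta/2}\big),\qquad z\in D.
\end{equation}

\subsection{The dipole moment}

\begin{lemma}\label{Gbound}
Let $\ell=\log(nd(a))$. Then
\[
\E_n^\bullet[\cG(a)]\le C+
\begin{cases}
\kappa\ell/\beta,&\beta<4,\\
\frac14\log\ell+\frac34\log\log\ell,&\beta=4,\\
0,&\beta>4.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let first $\beta>4$. The mean of $G(a,\cdot)$ over $\{|f|=r\}$, with respect to $\arg f$, is at most $\log(1/r)$. So \eqref{upper} gives
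\[
\E_n^\bullet[\cG(a)]\le Cn^\kappa\int_0^1t\max(t,1/n)^{-\beta/2}\,dt\le C.
\]

Let now $\beta\le4$. Put $\zeta_j=f_a(z_j)$; these points are almost surely distinct and nonzero. The Blaschke product $B(\zeta)=\prod_j\frac{\zeta-\zeta_j}{1-\bar\zeta_j\zeta}$ satisfies
\[
|B(0)|=e^{-\cG(a)},\qquad(1-|\zeta_j|^2)|B'(\zeta_j)|=e^{-\cG_j}.
\]
For an integer $m$ depending only on $\beta$, let
\[
\Phi(z)=\Big(\frac{1-|f(a)|^2}{1-\overline{f(a)}f(z)}\Big)^m,\qquad k(z)=|\Phi(z)|\,(1-|f_a(z)|^2).
\]
Then $\Phi(a)=1$ and $|\Phi|\le2^m$. Integrate $\Phi(f_a^{-1}(\zeta))/(\zeta B(\zeta))$ over the unit circle, where $|B|=1$. The residue theorem gives
\[
e^{\cG(a)}\le2^m+\frac Y{\min_j|\zeta_j|},\qquad Y=\sum_jk(z_j)e^{\cG_j}.
\]
By \eqref{near}, the mean of $-\log\min_j|\zeta_j|$ is bounded. Hence
\begin{equation}\label{GY}
\E_n^\bullet[\cG(a)]\le C+\E_n^\bullet[\log(1+Y)].
\end{equation}

Set $\tau(z)=d_n(z)/d(a)$ and $R(z)=1+|z-a|/d(a)$. By \eqref{fa} we have $k\le C\tau R^{-m-2}$, and also $\tau\le CR$. For $e\ge1$ and $M>e+2$, splitting $D$ according to whether $\tau\le1$ or $\tau>1$ gives
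\begin{equation}\label{int}
\int_D\tau^eR^{-M}d_n^{-2}\,d^2z\le\begin{cases}C_{e,M},&e>1,\\C_M\ell,&e=1.\end{cases}
\end{equation}

Suppose that $\beta<4$. Let $\alpha=\min(1,\beta)$ and $T(z)=(nd_n(z))^{\kappa/\beta}$. We have $Y^\alpha\le\sum_jk(z_j)^\alpha e^{\alpha\cG_j}$ and
\[
e^{\alpha\cG_j}\le T(z_j)^\alpha+T(z_j)^{\alpha-\beta}e^{\beta\cG_j}.
\]
Use \eqref{upper} for the first term and \eqref{gnz} for the second. Since $n^\kappa d_n^{-\beta/2}=T^\beta d_n^{-2}$, they give the same bound, and
\[
\E_n^\bullet[Y^\alpha]\le C\int_Dk^\alpha T^\alpha d_n^{-2}\,d^2z\le C(nd(a))^{\alpha\kappa/\beta}\int_D\tau^eR^{-\alpha(m+2)}d_n^{-2}\,d^2z,\qquad e=\alpha\Big(\frac12+\frac2\beta\Big).
\]
Here $e>1$ precisely because $\beta<4$. Choose $m$ large. Then the last integral is bounded by \eqref{int}, and the claim follows from \eqref{GY} and Jensen's inequality.

Suppose that $\beta=4$. By H\"older's inequality,
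\[
1+Y\le\Big(1+\sum_jk(z_j)e^{4\cG_j}\Big)^{1/4}\Big(1+\sum_jk(z_j)\Big)^{3/4}.
\]
The first sum has mean at most $C\ell$, by \eqref{gnz} and \eqref{int}. The second is at most $C\cG(a)$. So the finite number $x=\E_n^\bullet[\cG(a)]$ satisfies $x\le C+\frac14\log\ell+\frac34\log(1+x)$, which gives the claim.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bounds in \eqref{profile} are contained in \eqref{upper}. By \eqref{rho}, Lemma \ref{insert} and Jensen's inequality,
\[
\rho_{n+1}(a)\ge c\,n^\kappa d(a)^{-\beta/2}\exp\big(-\beta\,\E_n^a[\cG(a)]\big).
\]
Lemma \ref{Gbound} now gives the lower bounds in \eqref{profile} and \eqref{critical}.

It remains to prove the upper bound in \eqref{critical}, so let $\beta=4$. We first show that
\begin{equation}\label{indep}
\big|\E_n^z[e^{-4\cG(z)}]-\E_n[e^{-4\cG(z)}]\big|\le Cn^{-1/2}\qquad\text{if }d(z)\ge n^{-1/10}.
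\end{equation}
Let $\Psi=e^{-4\cG(z)}=\prod_j|f_z(z_j)|^4$. Join $U=0$ to $U=4h(z,\cdot)$ by the path used in the proof of Theorem \ref{szego}. Every potential on it has scale $y=c\,d(z)$, and the derivative of $\E_U[\Psi]$ along it is $\Cov_U(\xi(\dot U),\Psi)$.

Let $y/2\le d(W)\le\delta$. The function $X|f_z|^4$ vanishes on $\gamma$, because $X$ is tangent, and its gradient is $O(y^{-3})$. Hence $|X\Psi|\le Cy^{-3}\sum_jd(z_j)$. By Lemma \ref{hprops}(b), \eqref{cov} and \eqref{Gamma}, the derivative is $O(\varepsilon_n(y)+y^{-3}n^{-1}\log n)$. This proves \eqref{indep}.

Let $a\in S$, and allow the constants to depend on $S$. The function $e^{-4\cG(z)}$ is subharmonic in $z$, so its mean over $\{|f_a|=r\}$, with respect to $\arg f_a$, is at least $e^{-4\cG(a)}$. By \eqref{rho}, \eqref{indep} and $\lambda_n\asymp1$,
\[
\E_{n+1}[\cG(a)]=\int_DG(a,z)\rho_{n+1}(z)\,d^2z\ge c\big(\E_n[e^{-4\cG(a)}]-Cn^{-1/2}\big)\int_{Cn^{-1/10}}^{1/2}\frac{dt}t.
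\]
The left side is $O(\log\log n)$ by Lemma \ref{Gbound}. Therefore $\E_n[e^{-4\cG(a)}]\le C\log\log n/\log n$. Applying \eqref{indep} and \eqref{rho} at the point $a$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{outliers}]
Let $N_S$ be the number of particles in $S$. If $\beta\ge4$, then $\E_n[N_S]\to0$ by Theorem \ref{main}. If $\beta<4$, then $\E_n[N_S]\ge c_S$, while $\E_n[N_S^2]\le C_S$ by Lemma \ref{counts}. So $\P_n[N_S\ge1]\ge c_S^2/C_S$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dipole}]
The estimate of $Z_n/Z_{n+1}$ is in Lemma \ref{insert}, and the upper bounds for $\E_n[\cG(a)]$ are in Lemma \ref{Gbound}. Apply Jensen's inequality to the identity in \eqref{rho}, and use $\E_n[H(a)]=O(1)$. This gives
\[
\beta\,\E_n[\cG(a)]\ge\kappa\log n-\log\rho_{n+1}(a)-C.
\]
The upper bounds in Theorem \ref{main} now give the matching lower bounds for $\beta\le4$. For $\beta>4$ it is enough that $\cG(a)\ge0$.
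\end{proof}

\end{document}
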